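\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\bt}{\bar{\otimes}}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\Sm}{\mathcal S}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\TM}{\mathfrak M}
\newcommand{\TN}{\mathfrak N}
\newcommand{\TD}{\mathfrak D}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\large\bf $L^{2}$-HOMOLOGY FOR FACTORS WITH PROPERTY $\Gamma$}
\end{center}
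\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\section{Introduction.}

We compute all the $L^2$-Betti numbers of the hyperfinite II$_1$ factor $R$ and, more generally, of every II$_1$ factor with property $\Gamma$. These numbers were defined by Connes and Shlyakhtenko \cite{CS}, for a tracial von Neumann algebra $(M,\tau)$, as
\[
\beta_k^{(2)}(M)=\dim_{M\bt M^o}H_k(M;M\bt M^o).
\]
The Hochschild homology in this formula is purely algebraic. One therefore cannot compute it by restricting to a dense subalgebra, and this has made even the hyperfinite case difficult.

The known vanishing theorems rely on the center. It is shown in \cite{CS} that all the numbers of positive degree vanish for abelian algebras (Corollary 5.4), and that the first one vanishes if the center is diffuse (Corollary 3.5). Thom extended the latter result to all degrees \cite[Theorem 2.2]{Th}. He also introduced a continuous version of the first Betti number. That version vanishes for factors with property $\Gamma$ by Alekseev and Kyed \cite{AK}, and for all finite von Neumann algebras by Popa and Vaes \cite{PV}. It does not determine the original invariant: Huang, Kudaybergenov, Sukochev and Yan \cite{HKSY} recently proved that $\beta_1^{(2)}(L(\mathbb F_n))=\infty$ for $2\le n<\infty$. They also proved that $\beta_1^{(2)}$ is either $0$ or $\infty$ for every II$_1$ factor with separable predual. As far as we know, no such factor was known to take the value $0$, and no Betti number of degree $k\ge2$ had been computed for any of them.

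We show that an asymptotic center is as good as a center. Our main result (Theorem \ref{main}) is that for every II$_1$ factor $M$ with property $\Gamma$,
\[
\beta_k^{(2)}(M)=0\qquad\text{for all }k\ge0 .
\]
Together with Thom's theorem, this gives the vanishing in positive degrees for all hyperfinite algebras. These results are the analogues of the theorem of Cheeger and Gromov for amenable groups \cite{CG}, and of its recent extension to inner amenable groups by Tucker-Drob \cite{TD}. In view of \cite{HKSY}, the first $L^2$-Betti number distinguishes $R$ from the free group factors.

The proof in \cite{CS} for abelian algebras goes through a flatness property of the inclusion $A\otimes A^o\subset A\bt A^o$, and Appendix I of that paper raises the question whether this property holds for hyperfinite algebras. We show in the Appendix that it fails for $R$. In fact our proof exploits this failure. Given finitely many $x\in M$, we construct $a,b\in M$ and a small projection $f$ such that the equation
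\[
(1-f)(az-zb)=(1-f)x
\]
can be solved, linearly in $x$, by an operator $z$ which commutes \emph{exactly} with a diffuse abelian subalgebra. This turns approximate commutation into an algebraic relation, which Hochschild homology can detect. For the higher degrees we arrange in addition that $z$ intertwines two copies of an infinite tensor product of matrix algebras. This allows us to treat the entries of a chain one after another.

Several ingredients come from elsewhere. Working relative to a subalgebra follows Thom's treatment of the center. Commuting matrix algebras with asymptotically central diagonals were used by Christensen, Pop, Sinclair and Smith \cite{CPSS} in bounded cohomology. The matrices $X,Y$ in Section 3 are the Calogero--Moser pair \cite{KKS}. The rescaling by diagonal matrices in that section is modelled on Strassen's degenerations of matrix multiplication \cite{St}.

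The method needs central sequences. It does not decide the case of full factors which have a Cartan subalgebra or are not prime, nor the higher Betti numbers of $L(\mathbb F_n)$.

\subsection{Notation.}

Traces on von Neumann algebras are faithful, normal and normalized, and $\tr$ is the normalized trace on matrices. We write $\otimes$ for algebraic and $\bt$ for von Neumann tensor products. The algebra of operators affiliated with $M$ is $\U(M)$, and $\U=\U(M\bt M^o)$. The rank $\rk\xi$ of $\xi\in\U$ is the trace of its left support. The exponent $p$ in $\|\cdot\|_p$ always satisfies $1\le p<\infty$.

\section{The Hochschild complex.}

\subsection{Affiliated coefficients.}

For a unital subalgebra $A\subset\U(M)$, let $C_k(A)=\U\otimes A^{\otimes k}$, with differential
\begin{align*}
\partial(\xi\otimes x_1\otimes\cdots\otimes x_k)={}&\xi(x_1\otimes1)\otimes x_2\otimes\cdots\otimes x_k\\
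&+\sum_{j=1}^{k-1}(-1)^j\xi\otimes x_1\otimes\cdots\otimes x_jx_{j+1}\otimes\cdots\otimes x_k\\
&+(-1)^k\xi(1\otimes x_k^o)\otimes x_1\otimes\cdots\otimes x_{k-1}.
\end{align*}
This complex of left $\U$-modules computes $\Tor_*^{A\otimes A^o}(\U,A)$. We call $\xi$ the coefficient of the tensor, and the $x_j$ its entries.

For a finite von Neumann algebra $N$, the ring $\U(N)$ is the two-sided Ore localization of $N$ at its non-zero-divisors. It is flat over $N$, and induction to $\U(N)$ preserves dimension \cite[Theorems 8.22 and 8.29]{Lu}. Hence $\beta^{(2)}_k(M)$ is the dimension of $H_k(C_*(M))$; see \cite[Section 3]{Th}.

\begin{lem}\label{local}
Suppose that for every cycle $\gamma\in C_k(M)$ there are projections $q\in M\bt M^o$, of trace arbitrarily close to $1$, such that $q\gamma$ is a boundary in $C_*(\U(M))$. Then $\beta_k^{(2)}(M)=0$.
\end{lem}

\begin{proof}
Put $A=\U(M)$. Then $A\otimes A^o$ is flat over $M\otimes M^o$, and
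\[
(A\otimes A^o)\otimes_{M\otimes M^o}M=A\otimes_MA=A .
\]
By flat base change, the inclusion $C_*(M)\subset C_*(A)$ is an isomorphism on homology. So every element of $H_k(C_*(M))$ is annihilated by projections of trace arbitrarily close to $1$. A module with this property has dimension zero \cite[Theorem 2.4]{Sa}.
\end{proof}

\subsection{The filtration associated to a subalgebra.}

Let $B\subset A$ be unital subalgebras of $\U(M)$. The tensors with at most $r$ entries outside $B$ span a subcomplex $\F_r(A,B)$ of $C_*(A)$; we put $\F_{-1}=0$. The quotient $\gr_r(A,B)=\F_r/\F_{r-1}$ is the direct sum of the spaces
\[
\U\otimes B^{\otimes m_0}\otimes(A/B)\otimes B^{\otimes m_1}\otimes\cdots\otimes(A/B)\otimes B^{\otimes m_r}.
\]
Its differential is given by the formula above, omitting the terms in which an entry from $A/B$ is multiplied with another such entry or with the coefficient.

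Let $B'\subset A'$ be a second pair, with $B\subset B'$. Let $\phi_1,\dots,\phi_r:A\to A'$ be $B$-bimodule maps which send $B$ into $B'$, and let $\kappa\in\U$ commute with $B\otimes B^o$. We obtain a $\U$-linear chain map
\[
[\kappa;\phi_1,\dots,\phi_r]:\gr_r(A,B)\to\gr_r(A',B')
\]
by replacing the coefficient $\xi$ with $\xi\kappa$ and applying $\phi_i$ to the $i$-th entry from $A/B$. It is additive in each of its arguments. We write $h\phi$ and $\phi h$ for the maps $x\mapsto h\phi(x)$ and $x\mapsto\phi(x)h$, and $\simeq$ for $\U$-linear chain homotopy.

\begin{lem}\label{slide}
If $h\in B'$ commutes with $B$, then
\begin{align*}
[\kappa(h\otimes1);\phi_1,\dots]&\simeq[\kappa;h\phi_1,\dots],\\
[\kappa;\dots,\phi_ih,\phi_{i+1},\dots]&\simeq[\kappa;\dots,\phi_i,h\phi_{i+1},\dots],\\
[\kappa;\dots,\phi_rh]&\simeq[\kappa(1\otimes h^o);\dots,\phi_r].
\end{align*}
For $r=0$ one has $[\kappa(h\otimes1)]\simeq[\kappa(1\otimes h^o)]$.
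\end{lem}

\begin{proof}
Let $\xi\kappa\otimes y_1\otimes\cdots\otimes y_k$ be the image of a tensor under $[\kappa;\phi_1,\dots,\phi_r]$. Let $n_1<\dots<n_r$ be the positions of the entries from $A'/B'$, and put $n_0=0$, $n_{r+1}=k+1$. For $0\le i\le r$, let $H$ send the original tensor to
\[
\sum_{n_i\le t<n_{i+1}}(-1)^t\,\xi\kappa\otimes y_1\otimes\cdots\otimes y_t\otimes h\otimes y_{t+1}\otimes\cdots\otimes y_k .
\]
In $\partial H+H\partial$, the terms in which $h$ is not multiplied with a neighbor cancel in pairs. The other terms telescope, since $h$ commutes with the entries from $B$. What remains is the tensor with $h$ absorbed in position $n_i$, minus the tensor with $h$ absorbed in position $n_{i+1}$. Here positions $0$ and $k+1$ both stand for the coefficient.
\end{proof}

\section{The equation $az-zb=x$.}

In this section $M_0$ is any tracial von Neumann algebra, and
\[
\A=\bigcap_{p<\infty}L^p(M_0)\subset\U(M_0).
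\]
This is an algebra by H\"older's inequality.

\subsection{Towers and their realizations.}

A \emph{tower} is an algebraic infinite tensor product $\TM=\bigotimes_{n\ge1}\TM^{(n)}$ of matrix algebras whose sizes belong to $\{2,4,8,\dots\}$. Let $\TM_n$ be the product of the first $n$ factors, with $\TM_0=\mathbb C$. Let $\TD_{\ge n}$ be the algebra generated by the diagonal matrices in the factors of index at least $n$. We call $\TD_{\ge1}$ the diagonal of $\TM$.

A \emph{weight} is a nondecreasing sequence $K=(K_n)$ of numbers $\ge1$. A \emph{$K$-realization} of $\TM$ is a unital algebra homomorphism $\psi:\TM\to M_0$ which preserves adjoints on the diagonal and satisfies
\[
\|\psi(m)\|\le K_n\|m\|\qquad(m\in\TM_n).
\]
It need not preserve adjoints elsewhere. Uniqueness of the trace on matrices gives $\tau\circ\psi=\tr$. A \emph{$K$-series} is a sequence $a=(a_n)$ with $a_n\in\TM_n$ and $\sum K_n\|a_n\|<\infty$. We then write $\psi(a)=\sum\psi(a_n)\in M_0$.

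Let $\E_n$ be the trace-preserving conditional expectation onto the commutant of $\psi(\TD_{\ge n})$ in $M_0$. It is a contraction on every $L^p$. For a weight $\omega$, put
\[
\Sm(\psi,\omega)=\Big\{x\in\A:\ \sum_n\omega_n\|x-\E_nx\|_p<\infty\text{ for all }p\Big\}.
\]
If $y$ commutes with $\psi(\TD_{\ge n})$, then
\begin{equation}\label{best}
\|x-\E_nx\|_p\le2\|x-y\|_p .
\end{equation}
Taking $y=\E_n(x_1)\E_n(x_2)$ for $x=x_1x_2$ shows that $\Sm(\psi,\omega)$ is an algebra. It contains $\psi(\TM)$ and the commutant of $\psi(\TM)$ in $\A$.

A tower $\TN$ is a \emph{subtower} of $\TM$ if each $\TM^{(n)}$ is the tensor product of $\TN^{(n)}$ with further matrix algebras. A \emph{twist} is then a unital homomorphism $\theta:\TN\to\TM$ which maps each $\TN_n$ into $\TM_n$ and is the identity on the diagonal of $\TN$. In that case $\psi\theta$ is a realization of $\TN$ for the weight $K_n\|\theta|_{\TN_n}\|$, and \eqref{best} gives
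\begin{equation}\label{incl}
\Sm(\psi,\omega)\subset\Sm(\psi\theta,\omega).
\end{equation}

The order of the quantifiers in the next statement is important. In particular, the twists do not depend on $\omega$.

\begin{prop}\label{solve}
Let $\TN$ be a tower and $0<\eps\le1$. There are a tower $\TM$ having $\TN$ as a subtower, and projections $f_n\in\TM_n$ with $\sum\tr(f_n)<\eps$, with the following property.

For every weight $K$ there are twists $\theta,\theta'$ such that, for every weight $\omega$, there are $K$-series $a,b$ and a weight $\omega'\ge\omega$ for which the following holds. For every $K$-realization $\psi$ of $\TM$ there is a linear map $S:\Sm(\psi,\omega')\to\A$, which is a bimodule map over the commutant of $\psi(\TM)$ in $\A$, such that:
\begin{enumerate}
\item[(i)] $(1-f^\psi)\big(\psi(a)S(x)-S(x)\psi(b)-x\big)=0$, where $f^\psi$ is the supremum of the range projections of the $\psi(f_n)$;
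\item[(ii)] $\psi\theta(m)\,S(x)=S(x)\,\psi\theta'(m)$ for all $m\in\TN$;
\item[(iii)] $\psi(b)\in\Sm(\psi\theta',\omega)$.
\end{enumerate}
\end{prop}

Note that $\tau(f^\psi)<\eps$, since the range projection of the idempotent $\psi(f_n)$ has trace $\tr(f_n)$. The proof takes up the rest of this section.

\subsection{The tower and the coefficients.}

We construct $\TM^{(n)}$ inductively, and omit the index $n$ from the auxiliary objects of the $n$-th stage. Let $\TN^{(n)}=M_k(\mathbb C)$, with matrix units $e_{ij}$. Choose a power $\ell$ of $2$ with $k/\ell<2^{-n-1}\eps$. Denote the matrix units of $M_{\ell^k}(\mathbb C)$ by $E_{ss'}$, where $s,s'\in\{1,\dots,\ell\}^k$. Put
\[
W_n=\TM_{n-1}\otimes\TN^{(n)}\otimes M_{\ell^k}(\mathbb C),
\]
and let $\PP_n$ be its basis of standard matrix units. Choose a power $N$ of $2$ with $|\PP_n|/N<2^{-n-1}\eps$, and set
\[
\TM^{(n)}=\TN^{(n)}\otimes M_{\ell^k}(\mathbb C)\otimes\bigotimes_{P\in\PP_n}M_N(\mathbb C).
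\]

In $M_N(\mathbb C)$, let $X=\operatorname{diag}(1,\dots,N)$. Let $Y$ have entries $Y_{ij}=1/(j-i)$ for $i\ne j$ and $Y_{ii}=0$. Then
\begin{equation}\label{CM}
[X,Y]=1-N\Omega,
\end{equation}
where $\Omega$ is the rank one projection onto the constant vectors. Write $X_P,Y_P,\Omega_P$ for the copies of these matrices in the factor indexed by $P$.

In $M_{\ell^k}(\mathbb C)$, let $V_j$ be the cyclic shift which raises the $j$-th coordinate of $s$ by one. Let $\pi$ be the sum of the $E_{ss}$ over those $s$ with all $s_i\ge2$. Put
\[
g=\prod_{P\in\PP_n}(1-\Omega_P),\qquad f_n=1-\pi g .
\]
Then $\tr(f_n)\le k/\ell+|\PP_n|/N<2^{-n}\eps$.

The remaining objects depend on numbers $\lambda_n,\delta_n\in(0,1]$ and on a sequence $1=\mu_0\ge\mu_1\ge\dots>0$, all to be chosen later. Put
\[
D_i=\sum_s\delta_n^{s_i}E_{ss},\qquad\Delta_n=\sum_ie_{ii}D_i,\qquad v_n=\sum_ie_{ii}V_i,\qquad u_n=v_1\cdots v_n .
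\]
Define the twists on $m\in\TN^{(n)}$ by
\[
\theta'(m)=\Delta_nm\Delta_n^{-1},\qquad\theta(m)=v_n\theta'(m)v_n^{-1}.
\]
Thus $\theta'(\TN_n)\subset W_n$, and $\theta(m)=u_n\theta'(m)u_n^{-1}$ for $m\in\TN_n$.

Each $P\in\PP_n$ is a tensor product of matrix units. If its last factor is $E_{ss'}$, its \emph{degree} is $\deg P=\sum_i(s'_i-s_i)$. Degrees add under nonzero products, and $|\deg P|<k\ell$. The \emph{level} $\lev P$ is the largest $j$ such that the factor of $P$ in $\TN^{(j)}$ is off-diagonal; it is $0$ if there is no such $j$. Put
\[
t_P=\mu_{\lev P}\,\lambda_n^{k\ell-\deg P},\qquad b_n=\sum_{P\in\PP_n}t_P\,PX_P,\qquad a_n=u_nb_nu_n^{-1}.
\]
Since $u_n$ is unitary, $\|a_n\|=\|b_n\|$.

\subsection{Solving at one stage.}

Fix a $K$-realization $\psi$ and drop it from the notation. An operator $y\mapsto\sum_\nu m_\nu ym'_\nu$, with $m_\nu,m'_\nu\in\TM_n$, has norm at most $K_n^2\sum\|m_\nu\|\|m'_\nu\|$ on every $L^p$. All operators of the $n$-th stage will have this form, so their bounds will be independent of $p$ and $\psi$.

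Every $y\in\A$ can be written uniquely as $\sum_{P\in\PP_n}Py_P$, with \emph{components} $y_P$ commuting with $W_n$. The maps $y\mapsto y_P$ have the form just described, with coefficients in $W_n$. Put $T_0=0$ and
\begin{align*}
T_ny&=(a_1+\dots+a_n)y-y(b_1+\dots+b_n)=u_n[b_1+\dots+b_n,\,u_n^{-1}y],\\
L_ny&=u_n\sum_{P\in\PP_n}t_P^{-1}\,Y_P\,(u_n^{-1}y)_P .
\end{align*}
The second expression for $T_n$ holds because $v_j$ commutes with $b_i$ for $j>i$. Let $\Z_n$ be the space of $z\in\A$ which commute with $\TD_{\ge n+1}$ and satisfy $\theta(m)z=z\theta'(m)$ for all $m\in\TN_n$.

\begin{lem}\label{one}
If $y$ commutes with $\TD_{\ge n+1}$ and with $X_P$ for all $P\in\PP_n$, then $L_ny\in\Z_n$ and $g\,T_nL_ny=gy$.
\end{lem}

\begin{proof}
The first assertion holds because $u_n^{-1}L_ny$ commutes with $W_n\supset\theta'(\TN_n)$. Put $y'=u_n^{-1}y$. Each $Y_Py'_P$ commutes with $W_n$, hence with $b_1,\dots,b_{n-1}$, and also with $X_{P'}$ for $P'\ne P$. Since $y'_P$ commutes with $X_P$, equation \eqref{CM} gives
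\[
T_nL_ny=u_n\sum_PP\,(1-N\Omega_P)\,y'_P .
\]
Finally, $g$ commutes with $W_n$ and $g\Omega_P=0$.
\end{proof}

\subsection{Keeping the earlier solutions.}

A solution found at stage $n-1$ has to be corrected when $a_n$ and $b_n$ are added. Let $z\in\Z_{n-1}$, and put $z^{(j)}=\sum_ie_{ij}ze_{ji}$. These elements commute with $\TN^{(n)}$ and with the diagonal of $\TM^{(n)}$, and $z=\sum_je_{jj}z^{(j)}$. Define
\begin{gather*}
\Xi z=\sum_{i\ne j}e_{ii}V_iV_j^{-1}\pi z^{(j)},\qquad z^+=\pi z+\delta_n\Xi z,\\
G_nz=z^++L_n\big(T_{n-1}(\pi z)-T_nz^+\big).
\end{gather*}

\begin{lem}\label{two}
For $z\in\Z_{n-1}$ one has $G_nz\in\Z_n$ and $g\,T_nG_nz=g\pi\,T_{n-1}z$. The numbers $\lambda_n,\delta_n$ can be chosen, independently of $\psi$ and of the sequence $\mu$, so that
\begin{gather}
K_n\sum_{P\in\PP_n}\lambda_n^{k\ell-\deg P}\|X_P\|\le2^{-n},\label{small}\\
\|G_nz-\pi z\|_p\le2^{-n}\|z\|_p\qquad\text{for all $p$ and all $z\in\Z_{n-1}$.}\label{near}
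\end{gather}
\end{lem}

\begin{proof}
The element $V_j^{-1}\pi$ is a sum of matrix units $E_{ss'}$, where $s$ is obtained from $s'$ by lowering the $j$-th coordinate by one. The projection $\pi$ removes the terms which wrap around. Conjugation by $D_i$ therefore multiplies $V_j^{-1}\pi$ by $\delta_n^{-1}$ if $i=j$, and fixes it otherwise. Hence
\begin{equation}\label{plus}
\begin{split}
v_n^{-1}z^+&=\sum_ie_{ii}\Big(V_i^{-1}\pi z^{(i)}+\delta_n\sum_{j\ne i}V_j^{-1}\pi z^{(j)}\Big)\\
&=\Delta_n\Big(\delta_n\sum_jV_j^{-1}\pi z^{(j)}\Big)\Delta_n^{-1}.
\end{split}
\end{equation}
The last bracket commutes with $\TN^{(n)}$, so $\theta(m)z^+=z^+\theta'(m)$ for $m\in\TN^{(n)}$. The same relation holds for $m\in\TN_{n-1}$, because the coefficients of $z\mapsto z^+$ lie in $\TM^{(n)}$. Thus $z^+\in\Z_n$.

The elements $\pi z$ and $z^+$ commute with $X_P$ for $P\in\PP_n$, and so do the coefficients of $T_{n-1}$ and $T_n$. Lemma \ref{one} therefore applies to the argument of $L_n$. Since $T_{n-1}(\pi z)=\pi T_{n-1}z$, this proves the first two assertions.

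For the estimate, write
\begin{equation}\label{three}
G_nz-\pi z=\delta_n\Xi z-L_n(a_nz^+-z^+b_n)-\delta_nL_nT_{n-1}\Xi z .
\end{equation}
We first check that this does not depend on $\mu$. Let $y$ be $z^+$ or $\Xi z$; both commute with the diagonal of $\TN_n$. An element commuting with that diagonal has only components of level $0$, and multiplying by it on either side does not change the levels of components. For $i\le n$, each $P\in\PP_i$ is a sum of elements of $\PP_n$ of the same level. It follows that
\[
u_n^{-1}\big(u_iPX_Pu_i^{-1}y-yPX_P\big)
\]
has only components of level $\lev P$. So in $L_n(a_iy-yb_i)$ the factor $\mu_{\lev P}$ coming from $a_i$ and $b_i$ cancels against the factor $\mu_{\lev P}^{-1}$ coming from $L_n$. We may thus estimate \eqref{three} with all $\mu_j$ equal to $1$.

By the first line of \eqref{plus}, the element $w=u_n^{-1}z^+$ has only components of degree $1$. Hence $[P,w]$ has only components of degree $\deg P+1$. For $P'$ of that degree, $t_P/t_{P'}=\lambda_n$. Since $w$ commutes with the $X_P$, we obtain
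\[
L_n(a_nz^+-z^+b_n)=\lambda_n\,u_n\sum_{P,P'\in\PP_n}Y_{P'}X_P\,[P,w]_{P'} .
\]
Its $L^p$-norm is at most $C\lambda_n\|z\|_p$, where $C$ depends only on $K_n$ and the matrix sizes. Choose $\lambda_n$ so that \eqref{small} holds and $C\lambda_n\le2^{-n-1}$. The operators $\Xi$ and $L_nT_{n-1}\Xi$ are now fixed and do not involve $\delta_n$. Choosing $\delta_n$ small gives \eqref{near}.
\end{proof}

\subsection{Passage to the limit.}

\begin{proof}[Proof of Proposition \ref{solve}]
Given $K$, choose $\lambda_n,\delta_n$ by Lemma \ref{two}. This fixes $\theta$ and $\theta'$. Given $\omega$, put $\mu_j=2^{-j}/\omega_j$ for $j\ge1$. By \eqref{small}, $a=(a_n)$ and $b=(b_n)$ are $K$-series.

The terms of $\psi(b)$ of level less than $j$ commute with the diagonal of $\TN^{(i)}$ for all $i\ge j$. By \eqref{small}, the sum of the other terms has norm at most $\mu_j$. Since $\sum\omega_j\mu_j<\infty$, assertion (iii) follows from \eqref{best}.

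Let $\Lambda_n$ be a bound for $L_n$ on every $L^p$, independent of $\psi$, and put $\omega'_n=\max(\omega_n,\Lambda_1,\dots,\Lambda_{n+1})$. For $x\in\Sm(\psi,\omega')$, let $x_1=\E_1x$ and $x_n=\E_nx-\E_{n-1}x$ for $n\ge2$. Then $x_n$ commutes with $\TD_{\ge n}$, and $\|x_n\|_p\le\|x-\E_{n-1}x\|_p$ for $n\ge2$. Hence $\sum\Lambda_n\|x_n\|_p<\infty$. Define
\[
z_0=0,\qquad z_n=G_nz_{n-1}+L_nx_n\in\Z_n .
\]
By \eqref{near},
\[
\|z_n\|_p\le(1+2^{-n})\|z_{n-1}\|_p+\Lambda_n\|x_n\|_p ,
\]
so $(z_n)$ is bounded in every $L^p$. At the $n$-th stage $1-\pi$ is a projection of trace at most $2^{-n}$. H\"older's inequality gives
\[
\|z_n-z_{n-1}\|_p\le2^{-n/(2p)}\|z_{n-1}\|_{2p}+2^{-n}\|z_{n-1}\|_p+\Lambda_n\|x_n\|_p .
\]
Thus $z_n$ converges in every $L^p$ to an element $S(x)\in\A$, which satisfies (ii). Each map $x\mapsto z_n$ is a bimodule map over the commutant of $\psi(\TM)$, and hence so is $S$.

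Lemmas \ref{one} and \ref{two} give $gT_nz_n=g\pi T_{n-1}z_{n-1}+gx_n$. Multiplying by $\pi$, we get
\[
(1-f_n)\big(T_nz_n-T_{n-1}z_{n-1}-x_n\big)=0 .
\]
So the second bracket is annihilated on the left by $1-f^\psi$. Summing gives $(1-f^\psi)(T_nz_n-\E_nx)=0$, and (i) follows as $n\to\infty$.
\end{proof}

\section{Vanishing of the $L^2$-Betti numbers.}

\subsection{Central sequences.}\label{setting}

Let $M$ be a II$_1$ factor with property $\Gamma$. By Dixmier's theorem \cite{Di}, this means that for every finite subset of $M$ there are projections of trace $1/2$ whose commutators with its elements are arbitrarily small in $\|\cdot\|_2$.

Fix a finite set $F\subset M$. There are pairwise commuting unital $*$-subalgebras $Q_j\cong M_2(\mathbb C)$ of $M$, and minimal projections $d_j\in Q_j$, such that $\|[x,d_j]\|_2\to0$ for $x\in F$. Indeed, take a projection of trace $1/2$ which almost commutes with $F$ and with the matrix units of $Q_1,\dots,Q_{j-1}$. It is close to a projection $d_j$ of trace $1/2$ in the relative commutant of these algebras. That commutant is a II$_1$ factor, in which we complete $d_j$ to a system of matrix units.

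Let $M_0$ be the von Neumann algebra generated by $F$ and the $Q_j$, and define $\A\subset\U(M)$ as in Section 3. The relation $\|[x,d_j]\|_2\to0$ passes from the generators to all $x\in M_0$. By H\"older's inequality and the density of $M_0$ in $L^p$,
\begin{equation}\label{central}
\|[x,d_j]\|_p\to0\qquad\text{for all $x\in\A$ and all $p$.}
\end{equation}
For $J\subset\N$, let $Q_J$ be the von Neumann algebra generated by the $Q_j$ with $j\in J$. Let $B_J$ be the algebra of elements of $\A$ which commute with $Q_j$ for all $j\notin J$.

\subsection{The induction on the number of entries.}

Let $I,J\subset\N$ be disjoint, and let $A\subset\A$ be a subalgebra containing $B_{\N\setminus I}$, which is the commutant of $Q_I$ in $\A$. Call $\phi:A\to\A$ \emph{admissible} if it is a bimodule map over $B_{\N\setminus I}$. Then $\phi(1)\in B_I$, and so $\phi(x)=x\phi(1)\in B_{I\cup J}$ for $x\in B_J$. Admissible maps therefore define chain maps
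\[
[\kappa;\phi_1,\dots,\phi_r]:\gr_r(A,B_J)\to\gr_r(\A,B_{I\cup J})
\]
whenever $\kappa\in\U$ commutes with $B_J\otimes B_J^o$. Lemma \ref{slide} applies to every $h\in Q_I$. Call such a chain map \emph{$\eps$-small} if it is homotopic to a finite sum of maps $[\kappa_\nu;\dots]$ of the same kind with $\sum_\nu\rk\kappa_\nu\le\eps$.

\begin{prop}\label{induction}
For every $r\ge0$ and $0<\eps\le1$ there is a tower $\TM$ such that, for every weight $K$, there is a weight $\omega$ with the following property. Let $I,J,A,\kappa$ be as above and let $s\ge0$. Let $\psi_0,\dots,\psi_s$ be $K$-realizations of $\TM$ with values in $Q_I$, and let $\phi_1,\dots,\phi_{s+r}$ be admissible maps such that
\begin{enumerate}
\item[(a)] $\psi_{i-1}(m)\phi_i=\phi_i\psi_i(m)$ for $1\le i\le s$ and $m\in\TM$;
\item[(b)] $\phi_i(A)\subset\Sm(\psi_s,\omega)$ for $i>s$.
\end{enumerate}
Then $[\kappa;\phi_1,\dots,\phi_{s+r}]$ is $\eps$-small.
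\end{prop}

\begin{proof}
For $r=0$, take any tower and any $\omega$. Choose a diagonal projection $d^{(n)}\in\TM^{(n)}$ of trace $1/2$ for each $n$, and put $c_i=\sum_n3^{-n}\psi_i(d^{(n)})$. These operators are self-adjoint and their distributions have no atoms. Hence $\eta=c_0\otimes1-1\otimes c_s^o$ is invertible in $\U$. By (a), $c_{i-1}\phi_i=\phi_ic_i$. Repeated use of Lemma \ref{slide} gives
\[
[\kappa\eta^{-1}(c_0\otimes1);\phi_1,\dots,\phi_s]\simeq[\kappa\eta^{-1}(1\otimes c_s^o);\phi_1,\dots,\phi_s],
\]
that is, $[\kappa;\phi_1,\dots,\phi_s]\simeq0$.

We pass from $r$ to $r+1$. Let $\TN$ be the tower given by the induction hypothesis for $(r,\eps/3)$, and let $\TM$ be given by Proposition \ref{solve} for $(\TN,\eps/3)$. For a weight $K$, that proposition provides twists $\theta,\theta'$. Put
\[
K'_n=K_n\max\big(\|\theta|_{\TN_n}\|,\|\theta'|_{\TN_n}\|\big).
\]
Let $\omega$ be the weight which the induction hypothesis assigns to $K'$, and let $a,b,\omega'$ be given by Proposition \ref{solve} for this $\omega$. We claim that $\omega'$ has the required property for $r+1$.

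Let $\psi_0,\dots,\psi_s$ and $\phi_1,\dots,\phi_{s+r+1}$ satisfy (a) and (b) with the weight $\omega'$. Let $S$ be the map associated to $\psi_s$, and put $\sigma=S\circ\phi_{s+1}$. This map is admissible, and Proposition \ref{solve}(i) gives
\[
\phi_{s+1}=\psi_s(a)\,\sigma-\sigma\,\psi_s(b)+f^{\psi_s}\rho
\]
with $\rho$ admissible. We show that each of the three resulting chain maps is $\eps/3$-small.

Relation (a) extends to the $K$-series $a$ by norm convergence. By Lemma \ref{slide}, the first chain map is therefore homotopic to
\[
[\kappa(\psi_0(a)\otimes1);\phi_1,\dots,\phi_s,\sigma,\phi_{s+2},\dots].
\]
Apply the induction hypothesis, with $s+1$ in place of $s$, to the $K'$-realizations
\begin{equation}\label{list}
\psi_0\theta,\ \dots,\ \psi_s\theta,\ \psi_s\theta'
\end{equation}
of $\TN$. Condition (a) holds by Proposition \ref{solve}(ii), and condition (b) holds by \eqref{incl}. So this map is $\eps/3$-small.

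In the second chain map, we move $\psi_s(b)$ onto $\phi_{s+2}$ if $r\ge1$, and onto $\kappa$ if $r=0$. Since $\Sm(\psi_s\theta',\omega)$ is an algebra containing $\psi_s(b)$, the map $\psi_s(b)\phi_{s+2}$ takes its values in it. The induction hypothesis again applies to \eqref{list}.

For the third chain map, let $1\le i\le s$ and $x\in A$. By (a), we have $(1-f^{\psi_{i-1}})\phi_i(x)\psi_i(f_n)=0$ for all $n$. Hence
\[
\phi_if^{\psi_i}=f^{\psi_{i-1}}\phi_if^{\psi_i}.
\]
Using this identity and Lemma \ref{slide} for $i=s,s-1,\dots,1$, we see that the third map is homotopic to one of the form $[\kappa(f^{\psi_0}\otimes1);\dots]$. The rank of $\kappa(f^{\psi_0}\otimes1)$ is at most $\eps/3$.
\end{proof}

\subsection{The main theorem.}

\begin{lem}\label{lower}
Let $J\subset\N$ have infinite complement, let $\gamma\in\F_r(\A,B_J)$ be a cycle, and let $0<\eps\le1$. There are a set $J'\supset J$ with infinite complement and a projection $q\in M\bt M^o$ of trace at least $1-\eps$, such that $q\gamma$ is homologous in $C_*(\A)$ to a cycle in $\F_{r-1}(\A,B_{J'})$.
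\end{lem}

\begin{proof}
Write $\gamma$ as a sum of $n$ elementary tensors, each with at most $r$ entries outside $B_J$. Take $\TM$ and $\omega$ from Proposition \ref{induction} for $(r,\eps/n)$ and the constant weight $K=1$. By \eqref{central}, we can choose disjoint finite sets $I_1,I_2,\ldots\subset\N\setminus J$ such that $\TM^{(i)}$ has size $2^{|I_i|}$ and
\[
\|[x,d_j]\|_i\le\frac{2^{-i}}{|I_i|\,\omega_i}
\]
for all $j\in I_i$ and all entries $x$ of our tensors. Put $I=\bigcup I_i$. We can also arrange that $J'=I\cup J$ has infinite complement.

Let $\psi:\TM\to Q_I$ be a $*$-homomorphism which identifies each $\TM^{(i)}$ with $Q_{I_i}$, and its diagonal with the algebra generated by the $d_j$, $j\in I_i$. The conditional expectation onto the commutant of $d_j$ moves $x$ by $\|[x,d_j]\|_p$ in $L^p$. The expectation $\E_i$ is a limit of products of these commuting contractions. Hence every entry $x$ satisfies
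\[
\omega_i\|x-\E_ix\|_p\le\sum_{i'\ge i}2^{-i'}\qquad(i\ge p).
\]
So all the entries lie in the algebra $A=\Sm(\psi,\omega)$, which contains $B_{\N\setminus I}$.

Apply Proposition \ref{induction} with $s=0$, $\psi_0=\psi$, $\kappa=1$, and every $\phi_i$ equal to the inclusion $A\subset\A$. The image of $\gamma$ in $\gr_r(\A,B_{J'})$ is then homologous to a sum of tensors with coefficients $\xi\kappa_\nu$. Here $\xi$ runs through the $n$ coefficients of $\gamma$, and $\sum\rk\kappa_\nu\le\eps/n$. Let $1-q$ be the supremum of the left supports of the $\xi\kappa_\nu$; its trace is at most $\eps$. Then $q\gamma$ is a boundary in $\gr_r(\A,B_{J'})$, which is the assertion.
\end{proof}

\begin{thm}\label{main}
Let $M$ be a II$_1$ factor with property $\Gamma$. Then
\[
\beta_k^{(2)}(M)=0\qquad\text{for all }k\ge0 .
\]
\end{thm}

\begin{proof}
Let $\gamma\in C_k(M)$ be a cycle and $0<\eps\le1$. Make the choices of Section \ref{setting}, with $F$ the set of entries of $\gamma$. Then $\gamma\in\F_k(\A,B_\emptyset)$. Apply Lemma \ref{lower} successively for $r=k,k-1,\dots,0$. This gives projections $q_k,\dots,q_0$, each of trace at least $1-\eps$, such that $q_0\cdots q_k\gamma$ is a boundary in $C_*(\A)$.

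The projection $q=q_0\wedge\dots\wedge q_k$ has trace at least $1-(k+1)\eps$ and satisfies $qq_0\cdots q_k=q$. So $q\gamma$ is a boundary in $C_*(\A)\subset C_*(\U(M))$, and Lemma \ref{local} applies.
\end{proof}

\subsection{Some consequences.}

\begin{cor}
If $M$ is a II$_1$ factor with property $\Gamma$, the algebraic Hochschild cohomology $H^k(M,\U)$ vanishes for all $k$. In particular, every derivation $M\to\U$ is inner, with no continuity assumption.
\end{cor}

\begin{proof}
By \cite[Corollaries 3.3 and 3.7]{Th}, $H^k(M,\U)$ is the $\U$-dual of $H_k(C_*(M))$, and a $\U$-module of dimension zero has zero dual.
\end{proof}

\begin{cor}
Let $(M,\tau)$ be a tracial von Neumann algebra with separable predual.
\begin{enumerate}
\item[(a)] If $M$ is hyperfinite, then $\beta^{(2)}_k(M)=0$ for all $k\ge1$.
\item[(b)] If the relative commutant of $M$ in its ultrapower is diffuse, then $\beta^{(2)}_k(M)=0$ for all $k\ge0$.
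\end{enumerate}
\end{cor}

\begin{proof}
Write $M$ as the direct sum of an algebra with diffuse center and countably many factors. In case (a) each factor is a matrix algebra or $R$, and $R$ has property $\Gamma$. In case (b) each factor is of type II$_1$ and has property $\Gamma$. So every summand has vanishing $\beta_k^{(2)}$ in the stated range, by \cite[Theorem 2.2]{Th}, \cite[Proposition 2.9]{CS} and Theorem \ref{main}.

Let $z$ be the central projection complementary to finitely many of the summands. The $L^2$-homology of a finite direct sum is the direct sum of the $L^2$-homologies \cite[Proposition 2.5]{CS}. Hence $H_k(M;M\bt M^o)$ is the direct sum of a module of dimension zero and a module annihilated by $1-z\otimes z^o$. Each of its cyclic submodules therefore has dimension at most $\tau(z)^2$, which can be made arbitrarily small. The dimension of a module is the supremum of the dimensions of its finitely generated submodules, so it is zero.
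\end{proof}

\section{Appendix: Flatness for the hyperfinite factor.}

For $\Phi\in A\otimes A^o$, where $A$ is a tracial von Neumann algebra, consider right multiplication by $\Phi$. Following \cite{CS}, let $\beta^{(2)}(\Phi)$ be the dimension of its kernel in $L^2(A\bt A^o)$, minus the dimension of the closure of its kernel in $A\otimes A^o$. This is also the dimension of $\Tor_1^{A\otimes A^o}(A\bt A^o,W)$, where $W$ is the cokernel. Theorem 5.1 of \cite{CS} shows that these dimensions vanish for abelian $A$. For $R$ they can be arbitrarily close to the trivial upper bound $1$.

\begin{thm}
For every $\eps>0$ there is $\Phi\in R\otimes R^o$ with $\beta^{(2)}(\Phi)>1-\eps$.
\end{thm}

\begin{proof}
We may assume $\eps\le1$. Take a tower $\TN$ whose first factor has size $k>2/\eps$, with diagonal matrix units $e_{ii}$. Apply Proposition \ref{solve} with $\eps/2$ and $K=\omega=1$. Let $\psi$ be the inclusion of $\TM$ in its weak closure $M_0=R$, and write $a,b,f$ for $\psi(a),\psi(b),f^\psi$. Put
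\[
\Phi=\big((1-f)\otimes1\big)\,(a\otimes1-1\otimes b^o)\sum_ie_{ii}\otimes e_{ii}^o .
\]
Then $\rk\Phi\le1/k$, so the kernel in $L^2(R\bt R^o)$ has dimension at least $1-1/k$.

Let $R\otimes R^o$ act on $L^2(R)$ by left and right multiplication. This action is faithful because $R$ is a factor \cite{MvN}. For $x\in\TM$, the element $S(x)$ commutes with the $e_{ii}$ by Proposition \ref{solve}(ii). Hence $\Phi\cdot S(x)=(1-f)x$ by Proposition \ref{solve}(i).

Suppose that $\Psi\in R\otimes R^o$ satisfies $\Psi\Phi=0$. Then $\Psi((1-f)\otimes1)$ vanishes on the dense subspace $\TM$ of $L^2(R)$, and so it is zero. The kernel in $R\otimes R^o$ is thus contained in $(R\otimes R^o)(f\otimes1)$, whose closure has dimension $\tau(f)<\eps/2$. Therefore $\beta^{(2)}(\Phi)>1-1/k-\eps/2>1-\eps$.
\end{proof}

\end{document}
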